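\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\ot}{\otimes}
\newcommand{\va}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\FP}{FPdim}
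\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[Normalized cointegrals in positive characteristic]
{On normalized cointegrals and semisimple quantum doubles in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bulacu and Caenepeel computed the integral of the quantum double $D(H)$ of a
quasi-Hopf algebra $H$, and deduced that $D(H)$ is semisimple exactly when $H$
is semisimple and has a normalized cointegral. We prove that the condition on
the cointegral is superfluous in every characteristic $p>\dim H$, a bound that
cannot be relaxed to $p\geq\dim H$. For a semisimple Hopf algebra we show that
the condition is equivalent to $p\nmid\dim H$ as soon as $p\geq 2(\dim H)^{3/4}$
or $S^4=\Id$. In particular, Kaplansky's fifth conjecture holds for $p>\dim H$;
the previous bound, due to Etingof and Gelaki, was
$p>(\dim H)^{\varphi(\dim H)/2}$.
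\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Our purpose is to remove a hypothesis from the Maschke theorem for the quantum
double of a quasi-Hopf algebra $H$ of finite dimension $N$. Answering a
conjecture of Hausser and Nill, Bulacu and Caenepeel \cite{bc} built a two-sided
integral
\[
\TT=\mu^{-1}(\delta^2)\delta^1\rightharpoonup\lambda\bowtie r
\]
of $D(H)$ out of a left cointegral $\lambda$ on $H$ and a right integral $r$ in
$H$. They concluded that $\va_D(\TT)\neq0$, in other words that $D(H)$ is
semisimple, precisely when $H$ is semisimple and $\lambda$ is normalized, meaning
that $\lambda(S^{-1}(\alpha)\beta)\neq0$. We will prove that \emph{over a field of
characteristic $p>N$ the double $D(H)$ is semisimple if and only if $H$ is}
(Theorem~\ref{th:main}). This fails for $p=N$. For Hopf algebras we can go below
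$N$: \emph{if $p\geq2N^{3/4}$, or if $S^4=\Id$ and $p$ is arbitrary, then $D(H)$ is
semisimple if and only if $H$ is semisimple and $p\nmid N$}
(Corollary~\ref{co:hopf}).

In characteristic zero, the double of a semisimple $H$ is always semisimple. This
is due to Larson and Radford \cite{lr1} for Hopf algebras, and to Etingof, Nikshych
and Ostrik \cite{eno} in general. In characteristic $p$ the question is tied to
Kaplansky's fifth conjecture, which predicts that $S^2=\Id$ in a semisimple Hopf
algebra. Indeed, a Hopf algebra has a normalized cointegral when it is
cosemisimple, and Etingof and Gelaki \cite{eg}, extending \cite{lr2}, proved the
conjecture for Hopf algebras that are both semisimple and cosemisimple.
Sommerh\"auser \cite{som} showed that semisimplicity implies cosemisimplicity for
$p>(2N^2)^{2N^2-4}$. In \cite[Theorem 4.2]{eg} this was lowered to
$p>N^{\varphi(N)/2}$, where $N>2$ and $\varphi$ is Euler's function, and we are not
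aware of a better general bound. Our results therefore give Kaplansky's conjecture
for all $p>N$, and for all $p\geq2N^{3/4}$ that do not divide $N$.

The method of \cite{eg} is to lift $\Tr(S^2)$ to an algebraic integer $f$ whose
conjugates lie in $(0,N]$, and to estimate its norm. The bound is large because, a
priori, $f$ could be divisible by just one of the primes above $p$. In
characteristic zero, Ostrik \cite{os} proved that numbers like $f$, the formal
codegrees of a fusion category, generate Galois invariant ideals. His proof relies
on the semisimplicity of the center, which is the very property we are after. In
Section~\ref{se:galois} we prove his theorem in odd characteristic without using
the center. We let a cyclic group of order $\ell^j$, for a prime $\ell\neq p$,
rotate the invariants of a tensor power, and we let $j$ tend to infinity. Counting
by rotation goes back to McKay's proof of Cauchy's theorem \cite{mck}, and was
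applied to Hopf and quasi-Hopf algebras in characteristic zero in \cite{ksz,ns2}.
What makes it work here is that the category is defined over a finite field.

In Section~\ref{se:double} we combine this with an inequality for algebraic
integers. The outcome applies to every fusion category of rank different from two:
if $p$ exceeds its Frobenius--Perron dimension, then its global dimension is
non-zero. Section~\ref{se:hopf} deals with Hopf algebras, for which we also use
rotations of order $p^j$.

The statement that one would like to have is that $D(H)$ is semisimple if and only
if $H$ is semisimple and $p\nmid N$, with no other assumption. We do not prove this.
It remains open for quasi-Hopf algebras with $p<N$, and for Hopf algebras with
$p<\min(N,2N^{3/4})$ and $S^4\neq\Id$. The proofs of two lemmas, one arithmetical and
one on Jordan blocks, are postponed to the appendix, Section~\ref{se:app}.

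%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary results}\label{se:prel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Throughout, $k$ is a field of characteristic $p>0$, and quasi-Hopf algebras and their
modules are finite dimensional. We use the notation of \cite{bc}. Thus
$\Delta(h)=h_1\ot h_2$, the antipode of $H$ is $(S,\alpha,\beta)$, $\mu$ is the modular
element of $H^*$, and $\delta=\delta^1\ot\delta^2$ is Drinfeld's element of $H\ot H$.
If $\lambda$ and $r$ are non-zero, then $\TT$ is a non-zero two-sided integral of $D(H)$
\cite[Propositions 5.1 and 6.3]{bc}. A quasi-Hopf algebra is semisimple if and only if
its counit does not vanish on its integrals \cite{pan}. In particular, the
semisimplicity of $H$ and that of $D(H)$ are unaffected by extending $k$.

Fusion categories are taken over an algebraically closed field, and our reference for
them is \cite{egno}. We write $\Irr(\Cc)$ for the set of classes of simple objects of
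$\Cc$; its cardinality is the rank of $\Cc$. The Frobenius--Perron dimension and the
global dimension of $\Cc$ are
\[
\FP(\Cc)=\sum_{X\in\Irr(\Cc)}\FP(X)^2\in\mathbb{R},\qquad
\dim(\Cc)=\sum_{X\in\Irr(\Cc)}|X|^2\in k .
\]
Here $|X|^2$ is the squared norm of $X$. It equals $\dim(X)\dim(X^*)$ if $\Cc$ is pivotal.
We call $\Cc$ integral if all the $\FP(X)$ are integers. The modules over a semisimple
quasi-Hopf algebra $H$ form an integral fusion category, with $\FP(X)=\dim_kX$ and
$\FP(\Cc)=\dim_kH$. The following proposition collects known facts.

\begin{proposition}\label{pr:known}
Let $H$ be a semisimple quasi-Hopf algebra over an algebraically closed field, and
$\Cc$ its category of modules. The following assertions are equivalent:
\begin{itemize}
\item[(i)] $H$ has a normalized left cointegral;
\item[(ii)] $D(H)$ is semisimple;
\item[(iii)] $\dim(\Cc)\neq0$.
\end{itemize}
They imply that $p\nmid\dim_kH$. If $H$ is a Hopf algebra, they hold if and only if $H$
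is cosemisimple, if and only if $\Tr(S^2)\neq0$, and they imply that $S^2=\Id$.
\end{proposition}

\begin{proof}
The equivalence of (i) and (ii) is \cite[Corollary 5.2]{bc}. The $D(H)$-modules form
the center of $\Cc$, see \cite{maj,hn}, and the center of a fusion category is semisimple
exactly when the global dimension is non-zero \cite[Sections 2.5 and 2.6]{dss}. In that
case $\Cc$ lifts to the ring of Witt vectors of $k$ \cite[Theorem 9.3]{eno}. The lift is
integral, so its global dimension is $\dim_kH$ \cite[Proposition 8.24]{eno}, and this
integer reduces to $\dim(\Cc)\neq0$. The last assertions are found in \cite{lr1} and
\cite[Theorem 3.1]{eg}.
\end{proof}

Let $K$ be the Grothendieck ring of a fusion category $\Cc$, and let $\tau:K\to\ZZ$ be
the coefficient of the unit object $\one$. Then $\tau$ is a trace, and the bases $\{X\}$
and $\{X^*\}$, $X\in\Irr(\Cc)$, are dual for the form $\tau(xy)$. The algebra
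$K\ot\overline{\QQ}$ is semisimple. We let $\chi$ run over its irreducible characters, and
denote by $e_\chi$ the corresponding central idempotents. The \emph{formal codegree}
$f_\chi$ is the algebraic integer defined by the first of the following formulas, see
\cite[Section 2.2]{os}; the second one follows from it:
\begin{equation}\label{eq:codeg}
\sum_{X\in\Irr(\Cc)}\chi(X)X^*=f_\chi e_\chi,\qquad
\tau=\sum_\chi\frac{\chi}{f_\chi}.
\end{equation}
It is also shown there that
\begin{equation}\label{eq:cas}
\sum_{X\in\Irr(\Cc)}XX^*=\sum_\chi\chi(1)f_\chi e_\chi .
\end{equation}
Multiplication by the element \eqref{eq:cas} is given by a positive definite matrix with
largest eigenvalue $\FP(\Cc)$, so $0<f_\chi\leq\FP(\Cc)$. For a Galois automorphism $\sigma$
we denote by $\sigma\chi$ the character that takes the value $\sigma(\chi(x))$ at $x\in K$.
Then $f_{\sigma\chi}=\sigma(f_\chi)$.

If $p\neq2$, every fusion category $\Cc$ has a \emph{pivotalization} $\tC$; see
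\cite[Remark 3.1]{eno}, and \cite[Section 2.3.2]{gel} for positive characteristic. This is
a pivotal fusion category with a tensor functor to $\Cc$. Each $X\in\Irr(\Cc)$ has exactly
two simple preimages $X_\pm$, these exhaust $\Irr(\tC)$, and $|X_\pm|^2=|X|^2$. The unit is
$\one_+$, and tensoring with $\Pi=\one_-$ on either side interchanges $X_+$ and $X_-$. Hence
\begin{equation}\label{eq:piv}
\FP(\tC)=2\FP(\Cc),\qquad\dim(\tC)=2\dim(\Cc).
\end{equation}

In a pivotal category there are natural isomorphisms
\[
\varrho_{X,Y}:\Hom(\one,X\ot Y)\to\Hom(\one,Y\ot X)
\]
such that $\varrho_{X\ot Y,Z}=\varrho_{Y,Z\ot X}\,\varrho_{X,Y\ot Z}$ and
$\varrho_{X,\one}=\Id$, with the associativity and unit constraints omitted \cite{ns1}. The
\emph{rotation} of $\Hom(\one,X^{\ot n})$ is $\rho_n(X)=\varrho_{X,X^{\ot(n-1)}}$. It satisfies
\begin{equation}\label{eq:rot}
\rho_n(X)^n=\Id,\qquad\rho_{mn}(X)^m=\rho_n(X^{\ot m}).
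\end{equation}

Finally, once bases are chosen, the structure of a pivotal fusion category consists of
finitely many scalars subject to polynomial equations; we include among these scalars the
entries of the inverses of all structural isomorphisms. They generate a finitely generated
$\FF_p$-algebra, which admits a homomorphism to $\overline{\FF}_p$. Applying it we get a
pivotal fusion category over $\overline{\FF}_p$ with the same Grothendieck ring. We refer to
this procedure as \emph{specialization}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rotations and the Galois symmetry of formal codegrees}\label{se:galois}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $\Cc$ be a pivotal fusion category over $k=\overline{\FF}_p$, with Grothendieck ring $K$.
Its structure constants lie in a finite field $\FF_Q$. Consequently, every $\rho_n(X)$ can be
represented by a matrix with entries in this one field $\FF_Q$.

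Fix a ring homomorphism $a\mapsto\overline{a}$ from the algebraic integers to $k$. It maps the
roots of unity of order prime to $p$ bijectively onto $k^\times$. The \emph{Brauer trace}
$\Br(T)$ of an invertible operator $T$ over $k$ is the sum of the roots of unity that
correspond to its eigenvalues, so that $\overline{\Br(T)}=\Tr(T)$. For a prime $\ell\neq p$ we put
\[
b_\ell(X)=\Br(\rho_\ell(X))\in\ZZ[\zeta_\ell],
\]
where $\zeta_n$ denotes a primitive $n$-th root of unity. The space
$\Hom(\one,(X\oplus Y)^{\ot\ell})$ is a direct sum indexed by the words of length $\ell$ in $X$
and $Y$. The rotation permutes the summands of the non-constant words freely, so together they
contribute zero to the Brauer trace. Thus $b_\ell$ is additive, and extends to a $\ZZ$-linear
map on $K$.

\begin{lemma}\label{le:cong}
Let $\ell\neq p$ be an odd prime, and $\ell^c$ the largest power of $\ell$ dividing
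$Q^{\ell-1}-1$. If $x\in K$ is the class of an object and $j\geq c$, then
\begin{equation}\label{eq:cong}
\tau(x^{\ell^{j+1}})\equiv b_\ell(x^{\ell^j})\pmod{\ell^{j+1-c}\ZZ[\zeta_\ell]}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ be the class of $X$, and $n=\ell^{j+1}$. For an $n$-th root of unity $\xi$, let $m(\xi)$
be the multiplicity of $\overline{\xi}$ as an eigenvalue of $\rho_n(X)$. By \eqref{eq:rot},
\[
\tau(x^n)-b_\ell(x^{n/\ell})=\sum_\xi m(\xi)(1-\xi^{n/\ell}),
\]
and only the primitive $n$-th roots contribute to this sum. The map $\xi\mapsto\xi^{Q^{\ell-1}}$
permutes them in orbits of length $n/\ell^c$, which is the order of $Q^{\ell-1}$ modulo $n$. It
preserves $\xi^{n/\ell}$, since $Q^{\ell-1}\equiv1\pmod\ell$. It also preserves $m(\xi)$, since
$\rho_n(X)$ is defined over $\FF_Q$. So the sum is divisible by $n/\ell^c$.
\end{proof}

These congruences determine $b_\ell$ from the fusion rules.

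\begin{theorem}\label{th:frob}
Let $L$ be a finite Galois extension of $\QQ$ that contains $\chi(K)$ for every irreducible
character $\chi$. For all but finitely many primes $\ell$, and every Frobenius element
$\sigma\in\Gal(L/\QQ)$ at a prime above $\ell$, we have
\begin{equation}\label{eq:frob}
b_\ell(x)=\sum_\chi\frac{\sigma(\chi(x))}{f_\chi}\in\ZZ,
\end{equation}
for all $x\in K$.
\end{theorem}

\begin{proof}
We discard $2$, $p$, the primes that ramify in $L$, and the primes $\ell$ for which $K/\ell K$ is
not semisimple. The latter are finite in number, since they divide the discriminant of the trace
form of the regular representation of $K$. Embed $\overline{\QQ}$ in $\overline{\QQ}_\ell$ in such
a way that the Frobenius automorphism $\phi$ of the maximal unramified extension of $\QQ_\ell$
restricts to $\sigma$ on $L$. Extend $\tau$, $b_\ell$ and the characters $\ZZ_\ell$-linearly to
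$R=K\ot\ZZ_\ell$. The classes of objects are dense in $R$, so \eqref{eq:cong} holds in
$\ZZ_\ell[\zeta_\ell]$ for every $x\in R$.

Call an element $x$ \emph{periodic} if $x^{\ell^m}=x$ for some $m\geq1$. For such an $x\in R$, let
$j$ tend to infinity in \eqref{eq:cong} through the multiples of $m$. We find that
$b_\ell(x)=\tau(x^\ell)$. In any representation, the non-zero eigenvalues of $x$ are roots of unity
of order prime to $\ell$, so $\chi(x^\ell)=\phi(\chi(x))$. By \eqref{eq:codeg},
\[
b_\ell(x)=\sum_\chi\frac{\phi(\chi(x))}{f_\chi}.
\]
Both sides are $\ZZ_\ell$-linear functions of $x\in R$. The equality in \eqref{eq:frob} will
therefore follow if we show that the periodic elements span $R$.

The ring $R/\ell R$ is a product of matrix algebras over finite fields. It is spanned by central
multiples of idempotents, and these are periodic. Every periodic element of $R/\ell R$ lifts to a
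periodic element of $R$. Indeed, suppose that $x^{\ell^m}=x+\ell y$ with $x,y\in R$. Then $y$
commutes with $x$, and the binomial theorem shows that the sequence $x^{\ell^{mi}}$ converges; its
limit is periodic and congruent to $x$ modulo $\ell$. Nakayama's lemma now gives the claim.

Finally, the number \eqref{eq:frob} lies in $\ZZ[\zeta_\ell]\cap L$. This intersection is $\ZZ$,
because $\ell$ is totally ramified in $\QQ(\zeta_\ell)$ and unramified in $L$.
\end{proof}

In characteristic zero, the next result is \cite[Theorem 1.2]{os} together with
\cite[Theorem 8.51]{eno}.

\begin{corollary}\label{co:dnumber}
Let $f$ be a formal codegree of a fusion category $\Cc$ over any algebraically closed field of
characteristic $p$. If $p=2$, assume that $\Cc$ is pivotal. Then $\QQ(f)$ is an abelian extension
of $\QQ$, and $f/\sigma(f)$ is an algebraic unit for every Galois automorphism $\sigma$.
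\end{corollary}

\begin{proof}
If $p\neq2$ then $2f$ is a formal codegree of $\tC$. So we may assume that $\Cc$ is pivotal and,
by specialization, that $k=\overline{\FF}_p$. Let $\sigma\in\Gal(L/\QQ)$. By Chebotarev's theorem
we can apply Theorem~\ref{th:frob} to $\sigma^{-1}$. It shows that the function
\[
x\mapsto\sum_\chi\frac{(\sigma^{-1}\chi)(x)}{f_\chi}=\sum_\chi\frac{\chi(x)}{\sigma(f_\chi)}
=\tau(z_\sigma x),\qquad\text{where}\quad
z_\sigma=\sum_\chi\frac{f_\chi}{\sigma(f_\chi)}\,e_\chi ,
\]
takes integer values on $K$. Its values at the simple objects are the coordinates of $z_\sigma$,
so $z_\sigma\in K$. Hence the eigenvalues $f_\chi/\sigma(f_\chi)$ of $z_\sigma$ are algebraic
integers. Their inverses have the same form, so they are units.

Since $z_\sigma\in K$, we have $\gamma(\chi(z_\sigma))=(\gamma\chi)(z_\sigma)$ for all
$\gamma\in\Gal(L/\QQ)$. This says that $\gamma\sigma(f_\chi)=\sigma\gamma(f_\chi)$. Therefore
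$f_\chi$ is fixed by all commutators.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The semisimplicity of a quantum double}\label{se:double}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
By Corollary~\ref{co:dnumber}, a formal codegree $f$ that is divisible by one prime above $p$ is
divisible by all of them. If $p$ is unramified in $\QQ(f)$, it follows that $p$ divides $f$, so
that some conjugate of $f$ is at least $p$. The next lemma takes ramification into account. It is
proved in Section~\ref{se:app}.

\begin{lemma}\label{le:arith}
Let $f$ be a totally positive algebraic integer and $F=\QQ(f)$. Assume that
\begin{itemize}
\item[(a)] $F/\QQ$ is abelian and $f/\sigma(f)$ is a unit for all $\sigma\in\Gal(F/\QQ)$;
\item[(b)] $f$ belongs to the different of $F$;
\item[(c)] $\Tr_{F/\QQ}(1/f)\leq1$.
\end{itemize}
If the prime $p$ divides the norm of $f$ and is larger than all the conjugates of $f$, then
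$[F:\QQ]=2$ and $\Tr_{F/\QQ}(1/f)=1$.
\end{lemma}

\begin{theorem}\label{th:fusion}
Let $\Cc$ be a fusion category over an algebraically closed field of characteristic
$p>\FP(\Cc)$. If $\Cc$ is integral, or if its rank is different from $2$, then $\dim(\Cc)\neq0$.
\end{theorem}

\begin{proof}
If $p=2$ then $\Cc$ has rank one and there is nothing to prove, so let $p$ be odd. If $\Cc$ is
integral of rank $2$, the relation $X^2=1+mX$ forces $\FP(X)=1$. Then $X$ is invertible and
$\dim(\Cc)=2\neq0$. From now on the rank $n$ of $\Cc$ is different from $2$. Note that
$n\leq\FP(\Cc)<p$.

Let $K$ be the Grothendieck ring of $\tC$. The central involution $\Pi$ acts by a sign on each
irreducible representation; let $\mathcal{X}_\epsilon$ be the set of irreducible characters with
sign $\epsilon=\pm1$. This set is Galois stable. Each eigenspace of $\Pi$ in $K\ot\overline{\QQ}$
has dimension $n$, and $\tau(1+\epsilon\Pi)=1$. In view of \eqref{eq:codeg}, this means that
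\begin{equation}\label{eq:sums}
\sum_{\chi\in\mathcal{X}_\epsilon}\chi(1)^2=n,\qquad
\sum_{\chi\in\mathcal{X}_\epsilon}\frac{2\chi(1)}{f_\chi}=1 .
\end{equation}

Fix $\chi\in\mathcal{X}_\epsilon$, and put $f=f_\chi/2$ and $F=\QQ(f)$. By \eqref{eq:piv}, the
conjugates of $f$ lie in $(0,\FP(\Cc)]$. Let us check the hypotheses of Lemma~\ref{le:arith}.
Condition (a) is Corollary~\ref{co:dnumber}. Condition (c) follows from \eqref{eq:sums}, and
equality can hold in it only if $\mathcal{X}_\epsilon$ consists of $[F:\QQ]$ characters of degree
one, that is, only if $n=[F:\QQ]$. For (b), consider
\[
\omega_\chi=\sum_{X\in\Irr(\Cc)}\chi(X_+)X_+^* .
\]
We have $(1+\epsilon\Pi)\omega_\chi=f_\chi e_\chi$. So $\omega_\chi$ acts as $f$ in the representation
with character $\chi$, and as zero in the other irreducible representations of sign $\epsilon$. Let
$F'\supseteq F$ be the field generated by $\chi(K)$, and take $x$ in the inverse different of $F$.
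Summing over the embeddings $\sigma$ of $F'$, we obtain an element
\[
\sum_\sigma\sigma(x)\,\omega_{\sigma\chi}=
\sum_{X\in\Irr(\Cc)}\Tr_{F/\QQ}\bigl(x\Tr_{F'/F}(\chi(X_+))\bigr)X_+^*
\]
of $K$. It has the eigenvalue $xf$, which is therefore an algebraic integer. This shows that $f$ is
integral and satisfies (b).

As $n\neq2$, Lemma~\ref{le:arith} tells us that $p$ does not divide the norm of any $f_\chi$. By
\eqref{eq:sums}, it does not divide any $\chi(1)$ either. It follows from \eqref{eq:cas} that
multiplication by $\sum_{Y\in\Irr(\tC)}YY^*$ on $K$ has determinant prime to $p$, so this element is
invertible in $K\ot k$. The ring homomorphism $\dim:K\ot k\to k$ sends it to
$\dim(\tC)=2\dim(\Cc)$, which is thus non-zero.
\end{proof}

By \cite[Theorem 9.3]{eno}, all these categories lift to characteristic zero. We now arrive at our
main result.

\begin{theorem}\label{th:main}
For a quasi-Hopf algebra $H$ over a field $k$ of characteristic $p>\dim_kH$, the following
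assertions are equivalent:
\begin{itemize}
\item[(i)] $H$ is semisimple;
\item[(ii)] $H$ is semisimple and has a normalized left cointegral;
\item[(iii)] the integral $\TT$ satisfies $\va_D(\TT)\neq0$;
\item[(iv)] $D(H)$ is semisimple.
\end{itemize}
\end{theorem}

\begin{proof}
Assertions (ii), (iii) and (iv) are equivalent by \cite[Corollary 5.2]{bc} and \cite{pan}, and (ii)
contains (i). To deduce (iv) from (i), we may assume that $k$ is algebraically closed. Then the
$H$-modules form an integral fusion category $\Cc$ with $\FP(\Cc)<p$. So $\dim(\Cc)\neq0$ by
Theorem~\ref{th:fusion}, and Proposition~\ref{pr:known} applies.
\end{proof}

\begin{examples}
1) The algebra $H$ of $k$-valued functions on a cyclic group of order $p$ is a semisimple Hopf
algebra of dimension $p$. It is not cosemisimple, so $D(H)$ is not semisimple. Hence, for every
prime $p$, the smallest dimension of a semisimple quasi-Hopf algebra with a non-semisimple double
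is exactly $p$.\\
2) Rank two has to be excluded in Theorem~\ref{th:fusion}. In characteristic $5$, the Verlinde
category $\mathrm{Ver}_5^+$ has simple objects $\one$ and $X$, with $X^2=1+X$ and $\dim(X)=3$. Its
Frobenius--Perron dimension is $(5+\sqrt5)/2<5$, while its global dimension is $1+9=0$. Restrictions
on such categories of rank two are obtained in \cite{gel}.
\end{examples}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hopf algebras in smaller characteristic}\label{se:hopf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section $H$ is a Hopf algebra of dimension $N$. When $p\leq N$, the necessary condition
$p\nmid N$ has to be put to use. A first way of doing so is the following lemma, also proved in
Section~\ref{se:app}.

\begin{lemma}\label{le:jordan}
Let $A$ be a Hopf algebra over an algebraically closed field $k$, with $p\nmid\dim_kA$. Let $X$ be a
finite dimensional vector space, and $u\in\End(X)\ot A$ an invertible element such that
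$(\Id\ot\Delta)(u)=u_{12}u_{13}$. Denote by $1+y$ the unipotent part of $u$. If $y^{s-1}\neq0$, then
\[
s(s+1)\leq2\dim_kX\,\dim_kA .
\]
\end{lemma}

We will compare the traces of rotations of prime order with those of rotations of $p$-power order.
The link between them is a linear recurrence coming from Sweedler powers, as in \cite{kmn}.

\begin{theorem}\label{th:sublinear}
If $H$ is semisimple, $p\nmid N$ and $p\geq2N^{3/4}$, then $H$ is cosemisimple.
\end{theorem}

\begin{proof}
Suppose that $H$ is not cosemisimple. Then $N\geq2$, so $p$ is odd, and $\Tr(S^2)=0$. Specialize the
structure constants of $H$, together with the coordinates of an integral of counit $1$. This
preserves the dimension, semisimplicity and the equality $\Tr(S^2)=0$, so we may assume that
$k=\overline{\FF}_p$.

Let $\Cc$ be the category of $H$-modules. By Proposition~\ref{pr:known} and \eqref{eq:piv} we have
$\dim(\tC)=0$. The category $\tC$ inherits a fiber functor from $\Cc$. It is therefore the category of
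modules over a semisimple Hopf algebra $\tH$ of dimension $2N$, whose simple modules have dimension at
most $\sqrt N$. The pivotal structure is given by a grouplike element $g\in\tH$ such that
$S^2(h)=ghg^{-1}$. We have $\dim(X)=\Tr(g|_X)$, and $\varrho_{X,Y}$ is the restriction of
$v\ot w\mapsto w\ot g^{-1}v$ to the invariants of $X\ot Y$.

The order of $g$ divides $2N$ by \cite{nz}. Thus $\psi(X)=\Br(g|_X)$ defines a ring homomorphism from
the Grothendieck ring $K$ of $\tC$ to $\ZZ[\zeta_{2N}]$, and $\overline{\psi(X)}=\dim(X)$. With sums
taken over $X\in\Irr(\tC)$, define
\[
\omega=\sum_X\psi(X^*)X=f_\psi e_\psi,\qquad
P(n)=\sum_X\dim(X^*)\Tr(\rho_n(X))\in k .
\]
We establish three properties of the sequence $P(n)$.

First, $P(\ell)=1$ for almost all primes $\ell\equiv1\pmod{2N}$. Indeed, apply Theorem~\ref{th:frob} with
a field $L$ that contains $\zeta_{2N}$. A Frobenius element $\sigma$ at $\ell$ fixes $\psi$, so
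$(\sigma\chi)(\omega)$ is $f_\psi$ if $\chi=\psi$, and zero otherwise. Hence
\[
\sum_X\psi(X^*)\,b_\ell(X)=\sum_\chi\frac{(\sigma\chi)(\omega)}{f_\chi}=1 ,
\]
and the left hand side reduces to $P(\ell)$.

Secondly, $P(q)=0$ if $q>1$ is a power of $p$ with $q\equiv1\pmod{2N}$. In this case $\rho_q(X)$ is
unipotent, so its trace is $\tau(X^q)$; moreover $\dim(X)^q=\dim(X)$. The $q$-th power map of $K\ot k$ is
additive modulo commutators, and $\tau$ is a trace. Therefore $P(q)=\tau(\overline{\omega}^{\,q})$, where
$\overline{\omega}$ is the image of $\omega$ in $K\ot k$. But $\omega^2=f_\psi\omega$ and
$\overline{f_\psi}=\dim(\tC)=0$, so $\overline{\omega}^{\,2}=0$.

Thirdly, let $\Lambda$ be the integral of $\tH$ with $\va(\Lambda)=1$. It projects $X^{\ot n}$ onto its
invariants, and the description of $\varrho$ gives
\begin{equation}\label{eq:sweedler}
\Tr(\rho_n(X))=\Tr\bigl((g^{-1}\Lambda_1\Lambda_2\cdots\Lambda_n)|_X\bigr).
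\end{equation}
View the representation $u_X:\tH\to\End(X)$ as an element of the convolution algebra
$\Hom(\tH,\End(X))=\End(X)\ot\tH^*$. It is invertible, with inverse $u_X\circ S$, and
$u_X^n(\Lambda)=(\Lambda_1\cdots\Lambda_n)|_X$. By \eqref{eq:sweedler}, there are linear forms $\theta_X$,
independent of $n$, such that $P(n)=\sum_X\theta_X(u_X^n)$.

Let $u_X=t_X(1+y_X)$ be the multiplicative Jordan decomposition. As $k=\overline{\FF}_p$, there is a
multiple $m$ of $2N$, prime to $p$, such that $t_X^m=1$ for all simple $X$. For $n\equiv1\pmod m$ we get
\[
P(n)=\sum_{i\geq0}\binom{n}{i}\sum_X\theta_X(t_Xy_X^i).
\]
Assume that $y_X^{p-1}=0$ for all $X$. Then the right hand side is a polynomial of degree at most $p-2$
in the residue of $n$ modulo $p$. By the first property and Dirichlet's theorem, this polynomial takes
the value $1$ at each of the $p-1$ non-zero residues, so it is constant. By the second property, applied
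to a power $q\equiv1\pmod m$, it vanishes at zero. This is absurd.

Thus $y_X^{p-1}\neq0$ for some simple $X$. Lemma~\ref{le:jordan} applies to $A=\tH^*$ and $u=u_X$, and
yields $p(p+1)\leq4N\sqrt N$. This contradicts $p\geq2N^{3/4}$.
\end{proof}

When $S^4=\Id$ we need no bound on $p$. The proof uses the simplest case of the Brauer homomorphism,
see \cite{br}, which we recall. Let $k$ be algebraically closed. For a module $M$ over a group
$\langle c\rangle$ of order $p$, put
\[
B(M)=M^{c}/(1+c+\cdots+c^{p-1})M ,
\]
and call the elements of $(1+c+\cdots+c^{p-1})M$ norms. The functor $B$ is additive, it vanishes on free
modules, and $B(M)=M$ if the action is trivial. If $c$ is the cyclic shift on $W^{\ot p}$, then
$w\mapsto w^{\ot p}$ induces an additive, Frobenius semilinear bijection $W\to B(W^{\ot p})$, as one sees
by choosing a basis of $W$. If $W$ is an algebra, the norms form an ideal in the algebra of invariants,
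and this bijection is a ring isomorphism.

\begin{theorem}\label{th:s4}
If $H$ is semisimple, $p\nmid N$ and $S^4=\Id$, then $H$ is cosemisimple.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. If $p=2$, then $S^2$ is unipotent and
$\Tr(S^2)=N\neq0$. So let $p$ be odd, and let $\Lambda$ be the integral of $H$ with $\va(\Lambda)=1$.

Since $H$ is unimodular, Radford's formulas \cite{rad} provide a grouplike element $a$ such that
$\Lambda_2\ot\Lambda_1=\Lambda_1\ot S^2(\Lambda_2)a$ and $S^4(h)=aha^{-1}$. In our case $a$ is central.
Both $E=\Lambda_1\ot S^2(\Lambda_2)$ and $E(1\ot a)=\Lambda_2\ot\Lambda_1$ are idempotents, and this forces
$E(1\ot a)=E$. Thus
\begin{equation}\label{eq:flip}
\Lambda_2\ot\Lambda_1=\Lambda_1\ot S^2(\Lambda_2).
\end{equation}
For odd $n$, consider the algebra map
\[
\nabla_n:H\to H^{\ot n},\qquad
\nabla_n(h)=h_1\ot S^2(h_2)\ot h_3\ot\cdots\ot S^2(h_{n-1})\ot h_n .
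\]
As $S^2$ is a Hopf algebra involution, $\nabla_{pm}=\nabla_m^{\ot p}\circ\nabla_p$ for odd $m$. Through
$\nabla_n$, the space $H^{\ot n}$ is the tensor product of the regular module with other $H$-modules, so it
is free of rank $N^{n-1}$. The idempotent $E_n=\nabla_n(\Lambda)$ is invariant under the cyclic shift.
Indeed, by \eqref{eq:flip} its shift is
\begin{align*}
S^2(\Lambda_2)\ot\Lambda_3\ot\cdots\ot\Lambda_n\ot\Lambda_1
&=S^2(\Lambda_1)\ot\Lambda_2\ot\cdots\ot\Lambda_{n-1}\ot S^2(\Lambda_n)\\
&=\nabla_n(S^2(\Lambda))=E_n .
\end{align*}
In particular, there is a unique idempotent $\eta\in H$ such that $E_p-\eta^{\ot p}$ is a norm. For
$\xi\in H^*$ the form $\xi^{\ot p}$ vanishes on norms. Writing $\xi'=\xi\circ S^2$, we obtain
\begin{equation}\label{eq:eta}
\xi(\eta)^p=(\xi\xi'\xi\cdots\xi'\xi)(\Lambda),
\end{equation}
with $p$ factors on the right. Taking $\xi=\va$ gives $\va(\eta)=1$.

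We claim that $\eta=\Lambda$. Let $m$ be a power of $p$, and $n=pm$. The space $H^{\ot n}$ is a permutation
module for the cyclic group $C$ of order $n$, and $M=E_nH^{\ot n}$ is a direct summand of it, of dimension
$N^{n-1}$. Transitive permutation modules of a $p$-group are indecomposable, so $M$ is a direct sum of such
modules by the Krull--Schmidt theorem. The subgroup of order $p$ of $C$ acts freely on the regular summands,
which have dimension $n$, and trivially on all the others. Forming $B$ with respect to this subgroup, we
find that
\[
\dim_kB(M)\equiv N^{n-1}\pmod n .
\]
On the other hand, this subgroup acts on $H^{\ot n}=(H^{\ot m})^{\ot p}$ by the cyclic shift, and
$E_n=\nabla_m^{\ot p}(E_p)$ differs from $\nabla_m(\eta)^{\ot p}$ by a norm. So $B(M)$ corresponds to
$\nabla_m(\eta)H^{\ot m}$, which has dimension $N^{m-1}\dim_k(\eta H)$. Since $p\nmid N$, Euler's theorem gives
\[
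\dim_k(\eta H)\equiv N^{(p-1)m}\equiv1\pmod{pm}.
\]
Here $m$ is an arbitrary power of $p$, so $\dim_k(\eta H)=1$. From $\eta\Lambda=\Lambda$ we conclude that
$\eta H=k\Lambda$, and then $\eta=\Lambda$.

Suppose now that the radical of $H^*$ is non-zero, and let $I$ be its last non-zero power. Then $I^2=0$, so
\eqref{eq:eta} shows that $\xi(\Lambda)=0$ for all $\xi\in I$. As $I$ is an ideal, this contradicts the
non-degeneracy of the form $(\xi,\zeta)\mapsto(\xi\zeta)(\Lambda)$ on $H^*$. Hence $H^*$ is semisimple.
\end{proof}

\begin{corollary}\label{co:hopf}
Let $H$ be a Hopf algebra of dimension $N$ over a field of characteristic $p$. Assume that $p>N$, or that
$p\geq2N^{3/4}$, or that $S^4=\Id$. The following assertions are equivalent:
\begin{itemize}
\item[(i)] $D(H)$ is semisimple;
\item[(ii)] $H$ is semisimple and $p\nmid N$;
\item[(iii)] $H$ is cosemisimple and $p\nmid N$;
\item[(iv)] $S^2=\Id$ and $p\nmid N$.
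\end{itemize}
\end{corollary}

\begin{proof}
By \cite[Corollary 5.2]{bc} and \cite[Corollary 3.2]{eg}, each of (i) and (iv) says that $H$ is both semisimple
and cosemisimple; so they imply (ii) and (iii). Theorems~\ref{th:main}, \ref{th:sublinear} and \ref{th:s4} show
that (ii) implies (i). Applied to $H^*$, they show that (iii) implies (i).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}\label{se:app}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
It remains to prove Lemmas~\ref{le:arith} and \ref{le:jordan}.

\begin{proof}[Proof of Lemma~\ref{le:arith}]
Let $d=[F:\QQ]$, and write $\Nm$ for the norm from $F$ to $\QQ$. Since $F$ is abelian, all the primes above $p$
have the same inertia group $I$; let $e$ be its order. Normalize the valuations at these primes so that $p$ has
valuation $1$. By (a), $f$ has the same valuation $v>0$ at each of them. Let $\mathfrak{a}$ be the part of the
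ideal $(f)$ that is prime to $p$, and $A$ its norm. Then $\Nm(f)=p^{dv}A<p^d$, so $v<1$. Moreover $ev\in\ZZ$, and
$v\geq(e-1)/e$ by (b) and Dedekind's theorem on the different. Therefore
\[
e\geq2\qquad\text{and}\qquad v=\frac{e-1}{e}.
\]
We will use the following observation. If $0\neq x\in F$ is integral at the primes above $p$ and $xf$ is an
algebraic integer, then $x\mathfrak{a}$ is an integral ideal, and so
\begin{equation}\label{eq:norm}
|\Nm(x)|\geq1/A .
\end{equation}
It applies to
\[
s=\sum_{\sigma\in I}\frac1{\sigma(f)}\qquad\text{and}\qquad t=\Tr_{F/\QQ}(1/f).
\]
Indeed, $sf$ and $tf$ are integral by (a). Both $s$ and $t$ are fixed by $I$, so their valuations above $p$ are
integers; these are at least $-v>-1$, hence non-negative.

The totally positive number $s\prod_{\sigma\in I}\sigma(f)$ is a sum of $e$ products of $e-1$ conjugates of $f$, so
all its conjugates are smaller than $ep^{e-1}$. Taking norms and using \eqref{eq:norm}, we get
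\[
A^{e-1}p^{d(e-1)}=A^{-1}\Nm(f)^e<e^dp^{d(e-1)} .
\]
As $e\leq2^{e-1}$, it follows that $A<2^d$. Let $b$ be the denominator of the rational number $t$. Since
$t\mathfrak{a}$ is integral, $b$ divides $\mathfrak{a}$, so $b^d\leq A$ and $b=1$. By (c) we conclude that $t=1$.
Now the conjugates of $s$ have arithmetic mean $et/d=e/d$, and geometric mean at least $A^{-1/d}>1/2$. Since $e$
divides $d$, this forces $e=d$.

Finally, consider $x=p/f-1$. It is totally positive and satisfies \eqref{eq:norm}. Let $c_i$ be the $i$-th
elementary symmetric function of its $d$ conjugates. Then $c_1=p-d$, so that $p>d$, and the inequality between the
arithmetic and geometric means gives $c_i\geq\binom{d}{i}A^{-i/d}\geq\binom{d}{i}/A$. Therefore
\[
\frac pA=\Nm(1+x)=1+c_1+\sum_{i=2}^dc_i\geq1+p-d+\frac{2^d-1-d}{A}.
\]
Multiplying by $A\geq1$ we find that $p\geq p+2^d-2d$. Hence $d\leq2$, and $d=e=2$.
\end{proof}

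\begin{proof}[Proof of Lemma~\ref{le:jordan}]
Let $\End(X)\ot A$ act on $X\ot A$, with $A$ acting by left multiplication. This action is faithful, so $y$ has a
Jordan block of size at least $s$ on $X\ot A$. It suffices to show that $y$ has a block of each of the sizes
$1,\dots,s$.

Let $q$ be a power of $p$, and number the factors of $W=X\ot A^{\ot q}$ from $0$ to $q$. Let $c$ be the cyclic
permutation of the last $q$ factors for which $cu_{0i}c^{-1}=u_{0,i+1}$, and put $T=u_{01}c$. Then
\[
T^q=u_{01}u_{02}\cdots u_{0q},
\]
which is the action of $u$ on $W$ when $A$ acts diagonally on $A^{\ot q}$. The latter module is free of rank
$m=(\dim_kA)^{q-1}$. If $1+x$ is the unipotent part of $T$, then $1+x^q$ is the unipotent part of $T^q$. Hence $x^q$ is
similar to the direct sum of $m$ copies of $y$.

The numbers $n_i=\rk(x^{i-1})-\rk(x^i)$ form a non-increasing sequence. Let $a_b=\rk(y^{b-1})-\rk(y^b)$ be the number
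of Jordan blocks of $y$ of size at least $b$. Then
\[
ma_b=n_{q(b-1)+1}+\cdots+n_{qb} .
\]
Suppose that $y$ has no block of size $b$, for some $1\leq b\leq s$. Then $a_b=a_{b+1}$, and by monotonicity all the
$n_i$ with $q(b-1)<i\leq q(b+1)$ are equal. So $q$ divides $ma_b$, and hence $a_b$, because $p\nmid m$. As $q$ is an
arbitrary power of $p$, we get $a_b=0$. This contradicts the existence of a block of size at least $s$.
\end{proof}

\end{document}
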